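# The algebraic K-theory of Hermitian lattices, Euclidean spaces and matroids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, in all degrees, the K-theory of three basic non-additive proto-exact categories. For Hermitian vector bundles over a number ring we prove a Mayer–Vietoris theorem at the archimedean places. For Euclidean spaces we identify the K-groups with the fixed points of an involution on Quillen's K-groups. This also gives Milnor's conjecture for the compact groups O(n), U(n), Sp(n) in the stable range. For matroids we prove Wittich's conjecture that the K-theory spectrum is $H\mathbb Z\vee\mathbb S$.

## 1. Introduction

Dyckerhoff and Kapranov [DK, §2.4] attach K-groups to every proto-exact category. Mozgovoy [Mo] shows that Hermitian vector bundles, Euclidean spaces and pointed matroids form parabelian categories, so they carry canonical proto-exact structures. We determine the resulting K-theories.

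### Results

For $D\in\{\mathbb R,\mathbb C,\mathbb H\}$, let $\mathrm{Euc}(D)$ be the category of finite-dimensional inner product spaces over $D$ and linear maps of norm $\le1$. Write $\mathrm U_n(D)$ for O(n), U(n) or Sp(n), and $G^\delta$ for a group $G$ made discrete. Let $\sigma$ be the involution of Quillen's group $K_n(D)$ induced by $g\mapsto(g^*)^{-1}$.

Let $k$ be a number field with ring of integers $\mathcal O$. Put $R=k\otimes_{\mathbb Q}\mathbb R=\prod_{v\mid\infty}k_v$ and $\mathrm{Euc}(R)=\prod_v\mathrm{Euc}(k_v)$. A *metric* on an $R$-module is an inner product on each factor. Let $\mathrm{Bun}(\overline{\mathcal O})$ be the category of finitely generated projective $\mathcal O$-modules $P$ with a metric on $P_R=P\otimes_{\mathcal O}R$, and maps of norm $\le 1$. Write $K(\overline{\mathcal O})$ for its K-theory spectrum.

**Theorem A.** *The square of spectra*

$$\begin{array}{ccc}K(\overline{\mathcal O})&\longrightarrow&K(\mathrm{Euc}(R))\\ \downarrow&&\downarrow\\ K(\mathcal O)&\longrightarrow&K(R)\end{array}$$

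*is homotopy cartesian.*

**Theorem B.** *Let $D\in\{\mathbb R,\mathbb C,\mathbb H\}$.*

1. *For every $n\ge0$, the map $K_n(\mathrm{Euc}(D))\to K_n(D)$ is injective, with image the fixed subgroup $K_n(D)^\sigma$. The quotient $K_n(D)^-:=K_n(D)/K_n(D)^\sigma$ is a $\mathbb Q$-vector space.*
2. *For $m\ge1$ and $i<n\le\infty$, the map*
$$H_i(B\mathrm U_n(D)^\delta;\mathbb Z/m)\to H_i(B\mathrm U_n(D);\mathbb Z/m)$$
*is an isomorphism.*

**Corollary C.** *Put $K_n(R)^-=\prod_vK_n(k_v)^-$. There is a long exact sequence*

$$\cdots\to K_{n+1}(\mathcal O)\xrightarrow{r_{n+1}}K_{n+1}(R)^-\to K_n(\overline{\mathcal O})\to K_n(\mathcal O)\xrightarrow{r_n}K_n(R)^-\to\cdots$$

*The Dirichlet and Borel regulators factor through the natural maps $r_n$. For $n\ge1$,*

$$K_n(\overline{\mathcal O})\cong K_n(\mathcal O)_{\rm tors}\oplus\operatorname{coker}r_{n+1}.$$

*The map $K(\overline{\mathcal O})\to K(\mathcal O)$ is an equivalence with finite coefficients.*

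**Theorem D.** *Rank and ground set induce an equivalence $K(\mathrm{Mat}_*)\simeq H\mathbb Z\vee\mathbb S$, where $\mathrm{Mat}_*$ is the category of pointed matroids. In particular $K_n(\mathrm{Mat}_*)\cong\pi_n\mathbb S$ for all $n\ge1$.*

### Previously known results

*Hermitian bundles.* The group $K_0(\overline{\mathcal O})$ is classical [Ne, Ch. III]. I know of no earlier computation in positive degree. The higher arithmetic K-groups proposed by Deligne and Soulé and developed by Takeda [Ta] have the regulator built into their definition. The groups here are defined from the category alone.

*Compact groups.* Milnor [Mi] conjectured that $BG^\delta\to BG$ is a homology isomorphism with finite coefficients for every Lie group $G$, and proved this for solvable groups. Suslin [Su] proved it for the stable general linear groups, and Karoubi [Ka] for the stable complex orthogonal and symplectic groups. For the compact classical groups, Sah [Sa] proved homological stability and treated degree two. See [Du] for further results in low degrees. Bökstedt, Brun and Dupont [BBD] showed that $\mathrm O(n)^\delta$ and the isometry group of hyperbolic $n$-space have the same homology in a stable range. To my knowledge, the stable conjecture for the compact groups was open.

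*Matroids.* Eppolito, Jun and Szczesny [EJS] showed that $K_0(\mathrm{Mat}_*)=\mathbb Z^2$ and that $\pi_n\mathbb S$ injects into $K_n(\mathrm{Mat}_*)$. Jun, Sistko and Wright asked what else these groups contain. Wittich [Wi] proved $K_1(\mathrm{Mat}_*)=\mathbb Z/2$ and conjectured Theorem D.

Theorems A and D follow from a localization theorem for proto-exact categories (Theorem 3.1). Theorem B rests on a comparison between definite and indefinite forms (Proposition 6.1).

## 2. Conventions

Categories are essentially small and are identified with their classifying spaces. For a symmetric monoidal category or $E_\infty$-space $M$, let $\mathbf BM$ be the connective spectrum of its group completion. The functor $\mathbf B$ preserves finite products and geometric realizations. It sends integral homology equivalences to equivalences, because the bar construction preserves homology equivalences and produces connected H-spaces.

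In a proto-exact category $\mathcal C$, all subobjects and inclusions are understood to be admissible. A morphism $u:x\to y$ of Quillen's category $Q\mathcal C$ consists of subobjects $a\subset b\subset y$ and an isomorphism $x\cong b/a$. For $c\subset x$, let $u_*c\subset b$ be its inverse image. Then $u_*$ identifies the subobjects of $x$ with those of $y$ between $a$ and $b$, and it preserves subquotients. Every morphism of $Q\mathcal C$ is a monomorphism.

A chain $x_0\to\dots\to x_n=x$ in $Q\mathcal C$ amounts to a flag

$$0=c_0\subset c_1\subset\dots\subset c_{2n}\subset c_{2n+1}=x,\qquad x_i=c_{n+1+i}/c_{n-i}.$$

We denote it by $(x,c)$. Edgewise subdivision therefore gives $Q\mathcal C\simeq|S_\bullet\mathcal C|$, as in [Wa, §1.9].

All our categories have an exact symmetric monoidal structure $\oplus$ with unit $0$, namely direct or orthogonal sum. We put $K(\mathcal C)=\Sigma^{-1}\mathbf BQ\mathcal C$. Its homotopy groups are the K-groups $\pi_{n+1}|S_\bullet\mathcal C|$ of [DK].

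## 3. A localization theorem

Let $\mathcal D$ be a proto-exact category with such a sum. Let $\mathcal N\ni 0$ be a full subcategory that contains the middle term of an admissible sequence if and only if it contains both ends. Let $\mathcal Q$ be a symmetric monoidal category in which all morphisms are monomorphisms and the unit has no nontrivial automorphisms. Let $f:Q\mathcal D\to\mathcal Q$ be symmetric monoidal. Assume:

**(L1)** The image under $f$ of a morphism $b/a\to y$ is invertible if and only if $a,\ y/b\in\mathcal N$. Call this class of morphisms $w$.

**(L2)** For each $c\subset x$ there is a greatest subobject $\bar c\supset c$ of $x$ with $\bar c/c\in\mathcal N$, and $c\mapsto\bar c$ is monotone. The subobject $t(x)=\bar0\subset x$ satisfies $t(x\oplus y)=t(x)\oplus t(y)$.

It follows that, for $c\subset d$, we have $d/c\in\mathcal N$ if and only if $\bar c=\bar d$. Hence $\overline{u_*\bar c}=\overline{u_*c}$. Call $c$ *closed* if $c=\bar c$.

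We use four categories.

- $I_n$ is the groupoid of chains of length $n$ in $\mathcal Q$.
- $W_n$ is the category of chains of length $n$ in $Q\mathcal D$ and natural transformations with components in $w$. Explicitly, a morphism $(x,c)\to(y,d)$ is a morphism $u:x\to y$ in $w$ such that $d_i\subset u_*c_i$ for $i\le n$ and $u_*c_i\subset d_i$ for $i>n$, with all these quotients in $\mathcal N$.
- $W'_n$ has as objects the chains $(x,F)$ with $F_1,\dots,F_{2n}$ closed. A morphism $(x,F)\to(y,F')$ is a morphism $u\in w$ with $\overline{u_*F_i}=F_i'$ for $1\le i\le 2n$.
- For $E\in\mathcal N$, an object of $\mathcal L_n(E)$ is an object $(x,F)$ of $W'_n$ with an admissible monomorphism $E\to x$. Morphisms are the morphisms of $W_n'$ given by admissible monomorphisms under $E$.

For a flag $c=(c_1,\dots,c_{2n})$, put $c^+=(c_1,\dots,c_n,\bar c_{n+1},\dots,\bar c_{2n})$. The identity of $x$ gives morphisms in $W_n$

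$$(x,c)\to(x,c^+)\leftarrow(x,\bar c).\tag{1}$$

Thus a morphism $u:(x,F)\to(y,F')$ of $W_n'$ gives isomorphisms $f(x,F)\cong f(y,u_*F)\cong f(y,F')$. An isomorphism in $I_n$ is determined by its last component, which here is $f(u)$. So $f$ defines functors $W_n'\to I_n$ and $\mathcal L_n(E)\to I_n$.

**Theorem 3.1.** *Assume* (L1), (L2) *and*

**(L3)** *for all $n\ge0$ and $E\in\mathcal N$, the functor $\mathcal L_n(E)\to I_n$ is an integral homology equivalence.*

*Then $K(\mathcal N)\to K(\mathcal D)\to\Sigma^{-1}\mathbf B\mathcal Q$ is a cofibre sequence.*

The proof is modelled on Quillen's for abelian categories [Q, §5]. Here a subobject of $f(x)$ need not lift to $x$, so we work one simplicial degree at a time.

*Proof.* **Step 1.** The functor $p:W_n\to W_n'$, $(x,c)\mapsto(x,\bar c)$, is cofibred, with cocartesian arrows $(x,c)\to(y,u_*c)$. Its fibre over $(x,F)$ is the poset of flags with closure $F$, and (1) contracts this poset. By Quillen's Theorem A, $p$ is a homotopy equivalence. By (1), it commutes with the functors to $I_n$ up to natural isomorphism.

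**Step 2.** Let $u:x\cong b/a\to y$ lie in $w$. Then $u_*t(x)$ is an extension of $t(x)$ by $a$, so $a\subset u_*t(x)\subset t(y)$. This makes $t$ a symmetric monoidal functor $w\to Q\mathcal N$. We claim that

$$(t,f):W'_n\to Q\mathcal N\times I_n$$

is a homology equivalence.

For any functor $\phi:\mathcal X\to Q\mathcal N$ there is a natural equivalence $\mathcal X\simeq\operatorname{hocolim}_{E\in Q\mathcal N^{\rm op}}E\backslash\phi$. The category $E\backslash Q\mathcal N$ is contractible. So it suffices to show that $E\backslash t\to I_n$ is a homology equivalence for each $E$.

An object of $E\backslash t$ is a tuple $(x,F,a,b)$ with $a\subset b\subset t(x)$, together with an isomorphism $E\cong b/a$. Morphisms satisfy $u_*a=a'$ and $u_*b=b'$ and respect these isomorphisms. The full subcategory on which $a=0$ is therefore $\mathcal L_n(E)$. Its inclusion has the right adjoint

$$(x,F,a,b)\mapsto(x/a,\,F/a,\,0,\,b/a).$$

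This is well defined because $a\subset t(x)\subset F_i$ for $i\ge1$. It is a right adjoint because a morphism $u$ into $x$ with $u_*0=a$ is the same as an admissible monomorphism into $x/a$. The claim now follows from (L3).

**Step 3.** Consider the sequence of simplicial symmetric monoidal categories

$$\mathrm{Fun}([n],Q\mathcal N)\to W_n\to I_n.\tag{2}$$

The composite lands in the contractible groupoid of chains of isomorphisms between unit objects. By Steps 1 and 2, $(t,f)$ induces an equivalence $\mathbf BW_n\simeq\mathbf BQ\mathcal N\times\mathbf BI_n$. On $\mathrm{Fun}([n],Q\mathcal N)$, the functor $t$ is evaluation at $n$, which is a homotopy equivalence. So $\mathbf B$ turns (2) into a cofibre sequence for each $n$, and hence also after realization.

By the swallowing lemma [Wa, 1.6.5], the realization of (2) is $Q\mathcal N\to Q\mathcal D\to\mathcal Q$. ∎

To check (L3), fix $\xi\in I_n$ with automorphism group $G$. Let $Z$ be the *fibre*: the category of objects of $\mathcal L_n(E)$ together with an identification of their image with $\xi$. Over the component of $\xi$, the functor in (L3) is $Z_{hG}\to BG$. It therefore suffices to show, for every $\xi$, that

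$$Z\neq\varnothing\quad\text{and}\quad H_*(G;\widetilde H_*(Z))=0.\tag{3}$$

## 4. Matroids: proof of Theorem D

We omit base points from the notation. The admissible sequences are $M|A\to M\to M/A$. Let $\mathcal N$ consist of the matroids of rank zero. It is the category of finite pointed sets, so $K(\mathcal N)\simeq\mathbb S$ by the Barratt–Priddy–Quillen theorem (see [EJS]).

Let $\mathcal Q$ have objects $r\in\mathbb N$. Its morphisms $r\to s$ are the pairs $(\alpha,\beta)\in\mathbb N^2$ with $\alpha+r+\beta=s$. Composition and the monoidal structure are given by addition. The nerve of $\mathcal Q$ is the edgewise subdivision of $B\mathbb N\simeq S^1$, so $\Sigma^{-1}\mathbf B\mathcal Q\simeq H\mathbb Z$.

The rank $\rho$ defines $f:Q\mathrm{Mat}_*\to\mathcal Q$, sending $(M|B)/A\to M$ to $(\rho A,\ \rho M-\rho B)$. Condition (L1) is clear, and (L2) holds with the usual matroid closure.

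The groupoid $I_n$ is the discrete set of sequences $0\le r_1\le\dots\le r_{2n+1}=r$. An object of the fibre $Z$ is a matroid $M$ with a flag of flats $F_i$ of ranks $r_i$, containing $E$ as a set of loops. Here $F_{2n+1}$ is the ground set. Morphisms are embeddings as restrictions, under $E$, such that $F_i$ spans $F_i'$. We show that $Z$ is contractible.

For $1\le j\le r$, let $i(j)$ be the least $i$ with $j\le r_i$. Form $M^+$ from $M$ by adding elements $e_1,\dots,e_r$, placing $e_j$ freely in the span of $F_{i(j)}$. These are principal extensions [Ox, §7.2]. (Free coextensions play a related role in [Wi].) For a subset $X$ of $M$ and $J\subset\{1,\dots,r\}$,

$$\rho(X\cup e_J)=\min_{J'\subset J}\Big(\rho\big(X\cup\textstyle\bigcup_{j\in J'}F_{i(j)}\big)+|J\setminus J'|\Big).\tag{4}$$

Give $M^+$ the flag of closures of the $F_i$. For a morphism $M\to M'$ in $Z$, we have $\rho_M(X\cup F_i)=\rho_{M'}(X\cup F'_i)$. By (4), $M\mapsto M^+$ is therefore an endofunctor of $Z$.

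For nonempty $J'$ we have $\rho(\bigcup_{j\in J'}F_{i(j)})\ge\max J'\ge|J'|$. So the $e_j$ are independent, and $e_1,\dots,e_{r_i}$ is a basis of the closure of $F_i$.

Let $M_0$ be the direct sum of $E$ and the free matroid on $e_1,\dots,e_r$, with the flats $E\cup\{e_1,\dots,e_{r_i}\}$. The natural morphisms

$$M\to M^+\leftarrow M_0$$

contract $Z$.

Theorem 3.1 now gives a cofibre sequence $\mathbb S\to K(\mathrm{Mat}_*)\to H\mathbb Z$. The ground set functor is a retraction of the first map. ∎

## 5. Hermitian bundles: proof of Theorem A

All modules in this section are finitely generated and projective. The admissible sequences of $\mathrm{Bun}(\overline{\mathcal O})$ are the exact sequences of modules with the induced and quotient metrics.

### 5.1 Two auxiliary categories

Define $\mathcal S$ in the same way as $\mathrm{Bun}(\overline{\mathcal O})$, but allow the Hermitian form $h$ on $P_R$ to be positive *semidefinite*. This category is proto-exact. As for normed spaces [Mo, §2.2], the point is that for saturated submodules $P'\subset P''\subset P$, the two ways of inducing a seminorm on $(P''/P')_R$ agree.

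Let $\mathcal T$ be the category of triples $(P,V,h)$, where $V\subset P_R$ is an $R$-submodule and $h$ is a metric on $V$. Morphisms are $\mathcal O$-linear maps that take $V$ to $V'$ with norm $\le1$. The functor

$$(P,h)\mapsto\big(P^\vee,\ (P_R/\operatorname{rad}h)^\vee\big),$$

with the dual metric, is an equivalence $\mathcal S^{\rm op}\simeq\mathcal T$. So $\mathcal T$ is proto-exact. Its subobjects are the pairs $(P',V\cap P'_R)$ with $P'$ saturated. Its quotients carry the image of $V$ with the quotient metric.

An object of either category comes with a surjection $\pi:P_R\to U$, as follows.

| $\mathcal D$ | $U$ | target category $\mathcal B$ | $\mathcal N=\{U=0\}$ |
|---|---|---|---|
| $\mathcal S$ | $P_R/\operatorname{rad}h$ | $\mathrm{Euc}(R)$ | projective $\mathcal O$-modules |
| $\mathcal T$ | $P_R/V$ | $R$-modules | $\mathrm{Bun}(\overline{\mathcal O})$ |

In both cases $U$ is an exact functor $\mathcal D\to\mathcal B$, and it sends a subobject $P'$ to $\pi(P'_R)$. Take $\mathcal Q=Q\mathcal B$. Then (L1) holds. Condition (L2) holds with $\overline{P'}=P\cap\pi^{-1}(\pi P'_R)$, which is saturated because $R$-modules have no $\mathcal O$-torsion.

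An object of $I_n$ is an object $U\in\mathcal B$ with a flag $\Phi$ of $2n$ submodules. Fix $U$, $\Phi$ and $E\in\mathcal N$. Let $\mathcal A$ be the category whose objects are $\mathcal O$-modules $P$ with

- a split injection $E\to P$, and
- a map $\pi:P_R\to U$ killing $E_R$, such that $U$ and each $\Phi_i$ is spanned over $R$ by its intersection with $\pi(P)$.

Morphisms are split injections under $E$ and over $U$. Each object has exactly one closed flag lifting $\Phi$, namely $F_i=P\cap\pi^{-1}\Phi_i$.

Fix also a free module $P^0$ and a map $\pi^0:P^0_R\to U$ such that $\pi^0(P^0)$ contains generators of $U$ and of every $\Phi_i$.

**Proposition 5.1.** *The functors $P$ and $V$ induce an equivalence $K(\mathcal T)\simeq K(\mathcal O)\times K(\mathrm{Euc}(R))$.*

*Proof.* For $\mathcal D=\mathcal S$, the form on $P_R$ is pulled back from $U$, so the fibre $Z$ is $\mathcal A$. The natural maps $P\to P\oplus P^0\leftarrow E\oplus P^0$ contract it. Theorem 3.1 gives a cofibre sequence

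$$K(\mathcal O)\to K(\mathcal S)\to K(\mathrm{Euc}(R)),$$

and forgetting the form is a retraction of the first map. So $P$ and $P_R/\operatorname{rad}h$ induce $K(\mathcal S)\simeq K(\mathcal O)\times K(\mathrm{Euc}(R))$. Now dualize, using $Q\mathcal C\cong Q(\mathcal C^{\rm op})$. ∎

### 5.2 The localization sequence for $\mathcal T$

**Proposition 5.2.** *The sequence $K(\overline{\mathcal O})\to K(\mathcal T)\xrightarrow{U}K(R)$ is a cofibre sequence.*

*Proof.* For $P\in\mathcal A$, let $X(P)$ be the set of metrics on $\ker\pi$ that restrict to the given metric $h_E$ on $E_R$. The fibre $Z$ is the category of elements $\int_{\mathcal A}X$ of this presheaf. It need not be contractible. We determine its homotopy type and then verify (3).

**Step 1: a torsor.** Let $\widetilde X(P)$ be the set of all Hermitian forms on $P_R$, possibly indefinite, whose restriction to $\ker\pi$ lies in $X(P)$.

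Let $\mathcal M$ be the category of $R$-modules $M\supset E_R$ with a surjection $\pi:M\to U$ killing $E_R$. Its morphisms are *all* linear maps under $E_R$ and over $U$. Let $\Lambda(M)$ be the real vector space of Hermitian forms on $M$ whose restriction to $\ker\pi$ is zero.

The group $\Lambda(P_R)$ acts freely on $\widetilde X(P)$ by addition, with quotient $X(P)$. The bar construction therefore gives

$$Z\simeq\Big|[j]\mapsto\textstyle\int_{\mathcal A}\widetilde X\times\Lambda^j\Big|.\tag{5}$$

**Step 2: removing $\widetilde X$.** Let $\phi:\int_{\mathcal A}\widetilde X\to\mathcal M$ send $(P,\tilde h)$ to $P_R$. We claim that each comma category $\phi/M$ is contractible. Its objects are triples $(P,\tilde h,\alpha:P_R\to M)$.

Choose a lift $\alpha^0:P^0_R\to M$ of $\pi^0$ and a metric $g$ on $P^0_R$. For real $s>0$, let $\mathcal K_s\subset\phi/M$ be the full subcategory of objects for which $\tilde h\oplus sg$ is positive definite on

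$$\ker(\pi+\pi^0)\subset P_R\oplus P_R^0.$$

These subcategories increase with $s$. On this kernel, $0\oplus g$ is semidefinite with null space $\ker\pi$, and $\tilde h$ is positive definite on that null space. By compactness of the unit sphere, every object lies in some $\mathcal K_s$.

The inclusion $\mathcal K_s\to\phi/M$ is null-homotopic, through the natural morphisms

$$(P,\tilde h)\to(P\oplus P^0,\tilde h\oplus sg)\leftarrow(E\oplus P^0,h_E\oplus sg),$$

where $P^0_R$ maps to $M$ by $\alpha^0$. This proves the claim.

By cofinality, the map $\int_{\mathcal A}\widetilde X\times\Lambda^j\to\int_{\mathcal M}\Lambda^j$ is an equivalence for each $j$. These maps are simplicial in $j$. So (5) gives $Z\simeq\operatorname{hocolim}_{\mathcal M^{\rm op}}B\Lambda$.

**Step 3: a linear model.** Let $M^m=E_R\oplus U^{m+1}$, with $\pi$ the sum of the $U$-coordinates. This is a cosimplicial object of $\mathcal M$. A morphism $M^m\to M$ is an $(m+1)$-tuple of sections of $M\to U$. Sections exist, so the simplicial set $\operatorname{Hom}(M^\bullet,M)$ is contractible. Cofinality again gives

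$$Z\simeq|B\Lambda(M^\bullet)|.\tag{6}$$

The right side is a connected simplicial $\mathbb Q$-vector space. By the Milnor–Moore theorem, its reduced integral homology is naturally the augmentation ideal of the free graded-commutative $\mathbb Q$-algebra on its homotopy groups.

**Step 4: the centre kills the homology.** The scalar $\theta=2$ is central in $G=\operatorname{Aut}(U,\Phi)$. It acts compatibly on all the categories above by replacing $\pi$ with $2\pi$. The maps $1\oplus2$ form a cosimplicial isomorphism $(M^\bullet,2\pi)\cong(M^\bullet,\pi)$. So, under (6), $\theta$ acts by pulling back forms along $1\oplus\frac12$.

A form in $\Lambda(M^m)$ has zero $E_R\times E_R$ block. The simplicial vector space $\Lambda(M^\bullet)$ is the direct sum of its off-diagonal part and its $U^{m+1}\times U^{m+1}$ part. On these, $\theta$ acts by $\frac12$ and $\frac14$.

Thus $\theta$ is diagonalizable on $\widetilde H_*(Z)$, with eigenvalues $2^{-j}$ for $j\ge1$. In particular $\theta-1$ is an automorphism of this $G$-module. A central element acts trivially on group homology, so this automorphism induces zero on $H_*(G;\widetilde H_*(Z))$. These groups therefore vanish. This proves (3), and Theorem 3.1 applies. ∎

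### 5.3 End of the proof

Let $\mathcal T_0$ be the exact category of pairs $V\subset M$ of $R$-modules, that is, of short exact sequences. By additivity [Q, §3], the functors $M$ and $V$ induce $K(\mathcal T_0)\simeq K(R)\times K(R)$. Additivity also shows that

$$K(R)\xrightarrow{V\mapsto(V=V)}K(\mathcal T_0)\xrightarrow{M/V}K(R)$$

is a cofibre sequence.

The forgetful functor $\mathcal T\to\mathcal T_0$ maps the sequence of Proposition 5.2 to this one, and it is the identity on the third terms. So the square formed by the first two terms is homotopy cartesian. By Proposition 5.1, this square exhibits $K(\overline{\mathcal O})$ as the pullback of

$$K(\mathcal O)\times K(\mathrm{Euc}(R))\to K(R)\times K(R)$$

along the diagonal. This is Theorem A. ∎

## 6. Euclidean spaces: proof of Theorem B

Fix $D$. Let $\mathrm{Herm}$ be the groupoid of nondegenerate Hermitian spaces over $D$, and let $\mathrm{Pos}\simeq\coprod_nB\mathrm U_n(D)^\delta$ be the subgroupoid of positive definite ones. The superscript "top" means that morphism sets carry their usual topology. The *index* of a Hermitian form is the maximal dimension of a negative definite subspace.

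Flags in $\mathrm{Euc}(D)$ split orthogonally in a unique way, so $S_n\mathrm{Euc}(D)\simeq\mathrm{Pos}^n$. Hence $K(\mathrm{Euc}(D))\simeq\mathbf B\mathrm{Pos}$, compatibly with the forgetful maps to $K(D)$.

### 6.1 Definite and indefinite forms

**Proposition 6.1.** *The following square is homotopy cartesian:*

$$\begin{array}{ccc}\mathbf B\mathrm{Pos}&\longrightarrow&\mathbf B\mathrm{Herm}\\ \downarrow&&\downarrow\\ \mathbf B\mathrm{Pos}^{\rm top}&\longrightarrow&\mathbf B\mathrm{Herm}^{\rm top}.\end{array}$$

We first prove a lemma on Gram matrices. Fix $q\ge0$. Let $\Gamma_m$ be the set of Hermitian block matrices $g=(g_{ij})_{0\le i,j\le m}$, with $g_{ij}\in M_q(D)$, such that

- (i) $g$ has index at most $q$;
- (ii) $\sum_{i,j}t_it_jg_{ij}$ is negative definite for every $t\in\Delta^m$.

Deleting and repeating indices makes $\Gamma$ a nonempty simplicial set. Note that (ii) holds whenever $\|g_{ij}+1\|<1$ for all $i,j$, in the operator norm.

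**Lemma 6.2.** *The simplicial set $\Gamma$ is contractible.*

The idea of first making the simplices small comes from [BBD], which treats real hyperbolic space.

*Proof.* It suffices to show that every simplicial map $\gamma:T\to\Gamma$ from a finite ordered simplicial complex is null-homotopic. Put $d=\dim T$ and $\eta=1/(2d+4)$.

The map $\gamma$ is given by blocks $g_{vw}$ for vertices $v,w$ lying in a common simplex. Extend these bi-affinely to a function $g(x,y)$ of points $x,y$ lying in a common simplex. For any points $x_0,\dots,x_m$ of one simplex, the matrix $(g(x_i,x_j))$ lies in $\Gamma_m$.

*Subdivision.* Thus $g$ defines a map to $\Gamma$ on every ordered subdivision of $T$. This map is homotopic to $\gamma$. To see this, triangulate $|T|\times[0,1]$ compatibly with the prisms $\tau\times[0,1]$, $\tau\in T$, with $T$ at one end and the subdivision at the other. Then apply $g$ to the projections of the vertices.

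*Normalization.* Put $a(x)=-g(x,x)$, which is positive definite. On each prism define

$$\tilde g\big((x,s),(y,t)\big)=a(x)^{-s/2}\,g(x,y)\,a(y)^{-t/2}.$$

For every tuple of points in a prism, the resulting matrix satisfies (i). By uniform continuity and compactness, it satisfies (ii) when the tuple has small enough diameter. So $\tilde g$ defines a simplicial map on any sufficiently fine triangulation of the prisms.

Since $\tilde g((x,1),(x,1))=-1$, we may replace $T$ by a subdivision and $\gamma$ by a homotopic map so that $\|g_{vw}+1\|<\eta$ for all blocks.

*Perturbation.* To the vertices $(v,s),(w,t)$ of $T\times\Delta^1$, where $s,t\in\{0,1\}$, assign the block

$$g_{vw}+\tfrac12\,st\,\delta_{vw}.$$

The added matrix is positive semidefinite, so (i) holds. Every block is within $\eta+\frac12<1$ of $-1$, so (ii) holds. Hence $\gamma$ is homotopic to the map with blocks $g_{vw}+\frac12\delta_{vw}$.

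*Coning.* Add a cone vertex $*$, and put $g_{*v}=g_{v*}=g_{**}=-1$. A nondegenerate simplex of the cone has at most $d+2$ vertices. On such a simplex,

$$\big(g_{vw}+\tfrac12\delta_{vw}\big)=-J+\big(\tfrac12+\varepsilon\big),\qquad\|\varepsilon\|<(d+2)\eta=\tfrac12,$$

where every block of $J$ is the identity. The matrix $J$ has rank $q$, and $\frac12+\varepsilon$ is positive definite. So (i) holds, and (ii) holds as before. The perturbed map therefore extends over the cone. ∎

*Proof of Proposition 6.1.* Let $\mathcal C$ be the category of nondegenerate Hermitian spaces and isometric embeddings with positive definite orthogonal complement. Its groupoid of chains of length $j$ is $\mathrm{Herm}\times\mathrm{Pos}^j$. So $\mathcal C$ is the bar construction for the action of $\mathrm{Pos}$ on $\mathrm{Herm}$, and the cofibre of the top row is $\mathbf B\mathcal C$. Likewise the cofibre of the bottom row is $\mathbf B\mathcal C^{\rm top}$.

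The connected components of $\mathcal C$ are the subcategories $\mathcal C_q$ of spaces of index $q$. We must show that $\mathcal C_q\to\mathcal C_q^{\rm top}$ is a weak equivalence.

For $V\in\mathcal C_q$, let $\mathrm{Fr}(V)\subset\operatorname{Hom}_D(D^q,V)$ be the open set of maps along which the form pulls back to a negative definite one. It is a principal $GL_q(D)$-bundle over the contractible space of maximal negative definite subspaces. Hence every morphism induces a homotopy equivalence on $\mathrm{Fr}$. We obtain a fibre sequence

$$GL_q(D)\to\operatorname{hocolim}_{\mathcal C_q}\mathrm{Fr}\to\mathcal C_q,$$

which maps to the corresponding sequence for $\mathcal C_q^{\rm top}$.

By polar decomposition, $\mathrm{Fr}$ is equivalent to the functor on $\mathcal C_q^{\rm top}$ corepresented by the negative definite space $D^q$. Its homotopy colimit over $\mathcal C_q^{\rm top}$ is therefore contractible. It remains to show the same over $\mathcal C_q$.

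Let $A_m(V)$ be the set of tuples $(u_0,\dots,u_m)$ whose convex hull lies in $\mathrm{Fr}(V)$. The natural map $|A_\bullet(V)|\to\mathrm{Fr}(V)$ is a weak equivalence by the nerve theorem. Indeed, both sides are covered by contractible pieces indexed by the nonempty convex open subsets of $\mathrm{Fr}(V)$, compatibly with intersections.

For fixed $m$, the space $\operatorname{hocolim}_{\mathcal C_q}A_m$ is the category of tuples $(V,u_0,\dots,u_m)$. Such a tuple has a Gram matrix $g\in\Gamma_m$, which morphisms preserve.

The orthogonal complement of $u_0(D^q)$ in $V$ is positive definite. So the span of the images of the $u_i$ is nondegenerate of index $q$, and it is canonically $D^{q(m+1)}/\operatorname{rad}g$. For every $g\in\Gamma_m$, this quotient is thus an initial object among the tuples with Gram matrix $g$.

It follows that $\operatorname{hocolim}_{\mathcal C_q}A_m\to\Gamma_m$ is an equivalence. Hence $\operatorname{hocolim}_{\mathcal C_q}\mathrm{Fr}\simeq|\Gamma|$, which is contractible by Lemma 6.2. ∎

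### 6.2 End of the proof

For each spectrum $Y$ among $\mathbf B\mathrm{Pos}$, $\mathbf B\mathrm{Herm}$ and $K(D)$, let $Y^{\rm rel}$ be the fibre of the map to its connective topological version. We use three known results.

1. The map $K(D)\to K^{\rm top}(D)$ is an equivalence with finite coefficients (Suslin [Su]; see [We, §VI.3]). Equivalently, the groups $\pi_nK(D)^{\rm rel}$ are $\mathbb Q$-vector spaces.
2. For a ring $A\ni\frac12$ with involution there is a natural fibre sequence $K(A)_{hC_2}\to GW(A)\to L(A)$. Here $K(A)$ is connective, $C_2$ acts by duality, and the first map is induced by the hyperbolic functor. The connective cover of $GW(A)$ is the group completion of the groupoid of nondegenerate Hermitian forms over $A$ [Sc, Theorem 7.6 and Appendix A].
3. L-theory of real C\*-algebras is homotopy invariant [LNS, Theorems A and B].

Apply fact 2 to the simplicial ring $C(\Delta^\bullet,D)$ of continuous functions, as in [Sc, §10] and [LNS, §3]. Modules and forms over a simplex are trivial, so realization yields $K^{\rm top}(D)$ and $\mathbf B\mathrm{Herm}^{\rm top}$. By fact 3, both $L$ and $\tau_{<0}GW\simeq\tau_{<0}L$ are constant on this simplicial ring. Together with Proposition 6.1, this gives

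$$(\mathbf B\mathrm{Pos})^{\rm rel}\simeq(\mathbf B\mathrm{Herm})^{\rm rel}\simeq(K(D)^{\rm rel})_{hC_2}.$$

The hyperbolic functor followed by the forgetful functor induces $1+\sigma$. By fact 1, forgetting the form therefore induces an isomorphism of $\mathbb Q$-vector spaces

$$\pi_n(\mathbf B\mathrm{Pos})^{\rm rel}\cong\big(\pi_nK(D)^{\rm rel}\big)^\sigma.\tag{7}$$

*Proof of B(1).* Let $C$ be the cofibre of $\mathbf B\mathrm{Pos}\to K(D)$. Since $\mathrm U_n(D)\subset GL_n(D)$ is a homotopy equivalence, $\mathbf B\mathrm{Pos}^{\rm top}\simeq K^{\rm top}(D)$. So $C$ is also the cofibre of $(\mathbf B\mathrm{Pos})^{\rm rel}\to K(D)^{\rm rel}$. By (7), the composite

$$\pi_nK(D)^{\rm rel}\to K_n(D)\to\pi_nC$$

is onto for every $n$, with kernel the $\sigma$-fixed subspace. Thus $\pi_nC$ is a $\mathbb Q$-vector space, and there are exact sequences

$$0\to K_n(\mathrm{Euc}(D))\to K_n(D)\to\pi_nC\to0.$$

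The subgroup on the left is fixed by $\sigma$, because $(g^*)^{-1}=g$ for unitary $g$. On the quotient, $\sigma$ acts by $-1$, by the surjection above. The quotient is torsion-free, so the subgroup is exactly $K_n(D)^\sigma$. ∎

*Proof of B(2).* By the group completion theorem, on base components the map $\Omega^\infty\mathbf B\mathrm{Pos}\to\Omega^\infty\mathbf B\mathrm{Pos}^{\rm top}$ agrees in homology with $B\mathrm U_\infty(D)^\delta\to B\mathrm U_\infty(D)$. It is onto on $\pi_1$. By (7), its fibre is a connected infinite loop space whose homotopy groups are $\mathbb Q$-vector spaces. Such a space is $\mathbb Z/m$-acyclic. This proves the case $n=\infty$.

For $i<n$, the map $H_i(B\mathrm U_n(D)^\delta)\to H_i(B\mathrm U_{n+1}(D)^\delta)$ is bijective by Sah's stability theorem [Sa]. The same holds for the topological groups. The case of finite $n$ follows. ∎

## 7. Proof of Corollary C

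By Theorem A, the maps $K(\overline{\mathcal O})\to K(\mathcal O)$ and $K(\mathrm{Euc}(R))\to K(R)$ have the same cofibre. By Theorem B, its homotopy groups are the $\mathbb Q$-vector spaces $K_n(R)^-$. This gives the long exact sequence and the statement on finite coefficients.

Let $n\ge1$. The Dirichlet and Borel regulators on $K_n(R)$ are defined by classes in the continuous cohomology $H^n_{\rm cont}(GL_N(R);\mathbb R)$. These classes vanish on compact subgroups. So the regulators vanish on $K_n(\mathrm{Euc}(R))$ and factor through $K_n(R)^-$.

On $K_n(\mathcal O)$, the kernel of the regulator is the torsion subgroup. This is due to Kronecker for $n=1$ and to Borel [Bo] for $n\ge2$. Since the target of $r_n$ is torsion-free, it follows that $\ker r_n=K_n(\mathcal O)_{\rm tors}$. We obtain

$$0\to\operatorname{coker}r_{n+1}\to K_n(\overline{\mathcal O})\to K_n(\mathcal O)_{\rm tors}\to0.$$

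This sequence splits because $\operatorname{coker}r_{n+1}$ is divisible. ∎

**Examples.** In degree zero, $K_1(R)^-=\prod_{v\mid\infty}\mathbb R$ and $r_1$ is the logarithmic embedding of the units. We recover the classical description of $K_0(\overline{\mathcal O})$.

The involution $\sigma$ fixes $K_2(\mathbb R)$, since $\sigma\{a,b\}=\{a^{-1},b^{-1}\}=\{a,b\}$. Hence $K_1(\overline{\mathbb Z})=\mathbb Z/2$.

For every $n\ge1$, Quillen's finite generation theorem shows that the torsion subgroup of $K_n(\overline{\mathcal O})$ is $K_n(\mathcal O)_{\rm tors}\oplus(\mathbb Q/\mathbb Z)^{d}$, where $d=\operatorname{rank}K_{n+1}(\mathcal O)$.
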